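\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{geometry}
\allowdisplaybreaks
\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\PP}{\mathcal{P}}
\newcommand{\YY}{\mathcal{Y}}
\newcommand{\rr}{\mathfrak{r}}
\newcommand{\pd}{\partial}
\newcommand{\bu}{\mathbf{u}}
\newcommand{\be}{\mathbf{e}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\eps}{\varepsilon}
\newcommand{\norm}[1]{\|#1\|}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}{Proposition}[section]
\theoremstyle{remark}
\newtheorem{remark}{\bf Remark}[section]
\numberwithin{equation}{section}

\begin{document}
\title[Planar Riemann solutions for Navier-Stokes-Fourier equations]{Stability of Planar Riemann Solutions with Shocks, Rarefactions and Vortex Sheets for 3D Navier-Stokes-Fourier Equations}
\author{Claude}
\date{Autonomous unpublished manuscript}
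\maketitle

We prove that every planar Riemann solution of small amplitude is time-asymptotically stable for the three-dimensional (3D) Navier-Stokes-Fourier equations in $\R\times\T^2$. Each acoustic wave may be a shock, a rarefaction or absent, and the middle wave may carry jumps of both entropy and tangential velocity. There is no zero-mass condition and no relation between the wave strengths. When the tangential velocity jumps, viscous heating radiates sound of amplitude $t^{-1/2}$. We show that this displaces the shocks by a multiple of $\sqrt t$ and makes the $L^2$ distance to the composite wave unbounded. The proof applies the $a$-contraction method to a profile which contains the radiation, and whose shocks have strengths depending on time and on their own shifts.

\section{Introduction}
We consider the 3D Navier-Stokes-Fourier equations for an ideal polytropic gas,
\begin{equation}\label{NSF}
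\begin{cases}
\rho_t+\dv(\rho\bu)=0,\qquad q=(q_1,q')\in\Omega:=\R\times\T^2,\\
\rho(\bu_t+\bu\cdot\nabla\bu)+\nabla p=\dv\mathbb S(\bu),\\
c_v\rho(\theta_t+\bu\cdot\nabla\theta)+p\dv\bu=\kappa\Delta\theta+\mathbb S(\bu):\nabla\bu .
\end{cases}
\end{equation}
Here $\rho$ is the density, $\theta$ the temperature, and $\bu=(u,w)\in\R\times\R^2$ the velocity, split into its normal and tangential parts. We take $p=\rho\theta$, $c_v=1/(\gamma-1)$ with $\gamma>1$, and $\mathbb S(\bu)=\mu(\nabla\bu+\nabla\bu^t)+\lambda\dv\bu\,\mathbb I$. The constants satisfy $\mu,\kappa>0$ and $2\mu+3\lambda\ge0$. It is convenient to prescribe the data at $t=1$:
\begin{equation}\label{data}
(\rho,\bu,\theta)(1,q)\to(\rho_\pm,\bu_\pm,\theta_\pm)\quad\text{as }q_1\to\pm\infty .
\end{equation}

The solution is expected to approach a viscous version of the planar Riemann solution of the Euler equations with the same end states. That solution has two acoustic waves, each a shock or a rarefaction, separated by a contact discontinuity. Only the contact discontinuity can change $w$. Hence for generic end states it is a \emph{vortex sheet}.

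In one dimension, where $w$ is absent, the picture is well developed. Huang-Xin-Yang \cite{HXY} treated the viscous contact wave under general perturbations, and Huang-Li-Matsumura \cite{HLM} combined it with rarefactions. Patterns containing both a shock and a rarefaction were reached by Kang-Vasseur-Wang \cite{KVW1,KVW2} through the method of $a$-contraction with shifts \cite{KV}. We refer to Huang-Lee \cite{HL} for two shocks and a contact wave, to Chen \cite{Chen} for decay rates, and to Kwon-Meng-Vasseur \cite{KMV} for weak shocks of general systems.

In several dimensions, composite waves containing shocks have been studied for simpler systems. For barotropic flow in $\Omega$, Wang-Wang \cite{WW} treated one shock, Kang-Lee \cite{KL} two shocks, and Shi-Wang \cite{SW} a shock and a rarefaction. Meng \cite{Meng} treated two extremal waves for systems with positive definite viscosity. Vortex sheets of barotropic flow were studied by Huang-Xin-Xu-Yuan \cite{HXXY}. For \eqref{NSF}, the results we know concern single waves: rarefactions in $\Omega$ \cite{LWW} and, very recently, rarefactions \cite{DHLX}, contact waves \cite{HLWX} and shocks \cite{HX} in $\R^3$. The composite problem for \eqref{NSF} is recorded as open in \cite{SW}.

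In this paper we solve it for all end states near a constant state. The main obstacle appears neither in one-dimensional gas dynamics nor in barotropic flow. A vortex layer of width $\sqrt t$ produces heat at the rate $|w_+-w_-|^2t^{-1/2}$. The heated gas expands and acts as a piston on both sides. This effect is known at a formal level from Rayleigh's problem \cite{How,VD}. Since $t^{-1/2}$ is not square integrable, the perturbation of the usual composite wave does not stay in a bounded set of $L^2$, whereas the proofs in \cite{KVW2,HL,SW} rest on a uniform $L^2$ bound.

We therefore put the radiation and its reflections into the profile. On a side with a strong enough rarefaction, the radiation becomes the tail of that wave. Otherwise it is headed by a shock, even if the Riemann solution has none. The strength of this shock depends on its position and may tend to zero. We control it by the combination of a weight, a shift and a sharp Poincar\'e inequality used in \cite{KVW1,SW}. What makes this possible is that the resulting estimate is uniform in the shock strength.

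The paper is organized as follows. Section \ref{s2} describes the elementary waves and states the main result. Section \ref{s3} constructs the profile, the weight and the shifts, and reduces the theorem to two propositions. These are proved in Sections \ref{s4} and \ref{s5}.

\section{Preliminaries and main result}\label{s2}

\subsection{Planar flows and notations}
Put $v=1/\rho$, $s=c_v\log\theta+\log v$, $c=\sqrt{\gamma p/v}$, $c_p=c_v+1$ and $\nu=2\mu+\lambda$. We describe states by
\[Y=(p,u,w,s),\]
and write $\be_u,\be_s$ for the unit vectors in the $u$ and $s$ directions. In the mass coordinate $x$, planar solutions of \eqref{NSF} satisfy
\begin{equation}\label{lag}
\begin{gathered}
v_t-u_x=0,\qquad u_t+p_x=\Big(\frac{\nu u_x}v\Big)_x,\qquad w_t=\Big(\frac{\mu w_x}v\Big)_x,\qquad s_t=\frac Q\theta,\\
Q:=\Big(\frac{\kappa\theta_x}v\Big)_x+\frac{\nu u_x^2+\mu|w_x|^2}v .
\end{gathered}
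\end{equation}
With $\mathbf J=\pd(v,u,w,s)/\pd Y$, this reads $\mathbf J(Y)\PP(Y)=0$, where
\[
\PP(Y):=Y_t+\mathbf A(Y)Y_x-\mathbf B(Y)Y_{xx}-\mathbf C(Y)(Y_x,Y_x),\qquad \mathbf A(Y)Y_x=(c^2u_x,p_x,0,0),
\]
and $\mathbf B,\mathbf C$ are smooth.

Fix a state $Y_*$ and let $|Y_\pm-Y_*|\le\eps$. The Riemann solution has intermediate states $Y_l,Y_r=Y_*+O(\eps)$ with a common pressure $p_m$ and normal velocity $u_m$, and $w_l=w_-$, $w_r=w_+$. We write $c_*=c(Y_*)$, $c_r=c(Y_r)$, and so on, and set
\[\delta_+:=c_+-c_r,\qquad\delta_-:=c_--c_l .\]
The acoustic wave on the side $\pm$ is a shock if $\delta_\pm<0$, and a possibly trivial rarefaction if $\delta_\pm\ge0$. System \eqref{lag} is invariant under $(x,u)\mapsto(-x,-u)$. \emph{We describe all objects on the right side, usually omitting the index $+$, and define those on the left by reflection.}

The constants $C,c_0>0$, and those implied by $\lesssim$, $\sim$ and $O(\cdot)$, depend only on $Y_*$ and the coefficients of \eqref{NSF}. We write $o(1)$ for a bound which depends only on $\eps$ and tends to $0$ with $\eps$. Finally, $\norm\cdot$ is the $L^2$ norm, and
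\[\zeta:=x/\sqrt t,\qquad\langle\zeta\rangle:=(1+\zeta^2)^{1/2},\qquad\Gamma:=(t+x^2)^{-1}.\]

\subsection{Planar rarefaction waves}
Let $R(b)$ be the integral curve of $(1,1/c,0,0)$ through $Y_r$, parametrized by $c(R(b))=c_r+b$. The pressure increases along it. If $b_t+(c_r+b)b_x=0$, then $R(b)$ solves the inviscid system. For $\delta\ge0$ the centered rarefaction is $R(\min\{b^0,\delta\})$, where $b^0=(x/t-c_r)_+$.

For small $k>0$ we define another solution $b=b(t,x)>0$ by
\begin{equation}\label{bdef}
x=(c_r+b)t-k/b^2 .
\end{equation}
For $k=0$ we put $b=b^0$. When $k>0$, differentiation gives
\begin{equation}\label{bder}
0<b_x=\frac1{t+2k/b^3}\le\frac1t,\qquad b_{xx}=\frac{6kb_x^3}{b^4}>0,\qquad b_t<0,\qquad\frac{b_x}b\lesssim t^{-2/3}k^{-1/3}.
\end{equation}
In particular $\int b_{xx}dx\le1/t$ and $|b_{xxx}|\lesssim b_{xx}b_x/b$. Since $b-b^0=\min\{b,k/(tb^2)\}$, and $b^2\le k/(c_rt-x)$ for $x<c_rt$, we have
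\begin{equation}\label{bdist}
0\le b-b^0\le(k/t)^{1/3},\qquad\int_0^\infty(b-b^0)^2dx\lesssim k\log(t/k).
\end{equation}
For $|x|\le3c_*t/4$ we have $b=\sqrt k\,(c_rt-x)^{-1/2}+O(k/t)$, and each derivative gains a factor $1/t$.

\subsection{Planar viscous shocks}
For small $A>0$, let $\Sigma(A)$ be the state behind the right-going shock with upstream state $Y_+$ and $c(\Sigma(A))=c_++A$. We recall some classical facts \cite{Sm}. The speed is $\sigma(A)=c_++A/2+O(A^2)$, and the pressure jump is $d(A)\sim A$. The curve $\Sigma$ has second order contact at $Y_+$ with the integral curve through $Y_+$, and $\frac d{dA}s(\Sigma(A))\sim A^2$.

Let $\theta_p$ and $p_{vv}$ denote derivatives at fixed $s$. We define, with all quantities evaluated at $Y_*$,
\begin{equation}\label{consts}
\nu_1=\frac\nu{vc^2},\quad\nu_2=\frac{\kappa\theta_p^2}{v\theta},\quad\nu_*=\nu_1+\nu_2,\quad\beta=\frac{p_{vv}}{2c^5},\quad r_\pm=(1,\pm1/c,0,0).
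\end{equation}

\begin{lemma}\label{shock}
There is a travelling wave $S_A(x-\sigma(A)t)$ of \eqref{lag} from $\Sigma(A)$ to $Y_+$, and a function $y(\xi)$ increasing from $0$ to $1$ with $y(0)=\frac12$, such that
\begin{equation}\label{yode}
\nu_*y'=\beta d\,y(1-y)\big(1+O(\eps+A)\big),\qquad S_A'=-d\,y'\big(r_++O(\eps+A)\big).
\end{equation}
Moreover $|S_A''|+|S_A'''|\lesssim A^2y'$ and $|\pd_A(Ay)|\lesssim1$. If $S_A^\infty$ equals $\Sigma(A)$ for $\xi<0$ and $Y_+$ for $\xi>0$, then
\begin{equation}\label{Stail}
A^{-2}|S_A'|+A^{-1}|S_A-S_A^\infty|+|\pd_A(S_A-S_A^\infty)|\lesssim e^{-c_0A|\xi|}.
\end{equation}
\end{lemma}

\begin{proof}
We use the standard center manifold construction (cf. \cite{Pego}). Along the profile, $w=w_+$, $u-u_+=-\sigma(v-v_+)$ and
\begin{align*}
-\sigma\nu v'/v&=p-p_++\sigma^2(v-v_+),\\
-\kappa\theta'/(\sigma v)&=c_v(\theta-\theta_+)+p_+(v-v_+)-\tfrac12\sigma^2(v-v_+)^2 .
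\end{align*}
At $\sigma=c_+$ the linearization has one negative eigenvalue and a kernel tangent to the isentrope. So there is a center manifold $\theta=\Theta(v,\sigma)$, of any prescribed finite smoothness, containing both end states. On it, $v'$ is $(v-v(\Sigma))(v_+-v)$ times a regular function of $(v,\sigma)$. Put $y=(v-v(\Sigma))/(v_+-v(\Sigma))$. Then
\[
y'=Ay(1-y)\mathfrak g(y,A),\qquad S_A=\Sigma(A)+A\mathfrak s(y,A),
\]
where $\mathfrak g,\mathfrak s$ are regular up to $A=0$ and $\mathfrak g(\cdot,0)$ is constant.

To find this constant, note that the right side of the second profile equation is $\theta_+(s-s_+)+O(A^3)$. Insert this in the first equation and use $p_s=c^2\theta_p$ for $p=p(v,s)$. With coefficients evaluated at $Y_+$, we get
\[-c\nu_*p'=\tfrac12p_{vv}(v-v(\Sigma))(v_+-v)+O(A^3).\]
This proves \eqref{yode}. The remaining bounds follow from the scalar equation for $y$, written in the variable $A\xi$.
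\end{proof}

\subsection{Viscous contact wave and vortex layer}
At constant pressure $p_m$, the first and the last two equations in \eqref{lag} become
\begin{equation}\label{layer}
c_p\theta_t=p_m\Big[\Big(\frac{\kappa\theta_x}\theta\Big)_x+\frac{\mu|w_x|^2}\theta\Big],\qquad w_t=p_m\Big(\frac{\mu w_x}\theta\Big)_x,\qquad u_x=\frac{\theta_t}{p_m}.
\end{equation}

\begin{lemma}\label{contact}
(1) System \eqref{layer} has a solution $(\theta^C(\zeta),w^C(\zeta),u_m+t^{-1/2}U_0(\zeta))$, where $(\theta^C,w^C)$ connects $(\theta_l,w_-)$ to $(\theta_r,w_+)$. All derivatives of $\theta^C,w^C,U_0$ are $O(\eps e^{-c_0\zeta^2})$, and
\begin{equation}\label{J0}
J_0:=U_0(+\infty)-U_0(-\infty)\sim|w_+-w_-|^2 .
\end{equation}
We put $Y^C=(p_m,u_m,w^C,s(p_m,\theta^C))$.

(2) For any $\ell_\pm\in\R$, the linearization of \eqref{layer} at this solution has a solution of the form $(t^{-1/4}\theta_1(\zeta),t^{-1/4}w_1(\zeta),t^{-3/4}U_1(\zeta))$ such that $Y^1:=(0,0,w_1,c_p\theta_1/\theta^C)$ satisfies, with $|\ell|=|\ell_-|+|\ell_+|$,
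\[
|\pd_\zeta^jY^1|\lesssim|\ell|\langle\zeta\rangle^{-\frac12-j},\qquad|U_1'|\lesssim|\ell|\langle\zeta\rangle^{-\frac52},\qquad Y^1=\ell_\pm|\zeta|^{-\frac12}\be_s+O(|\ell||\zeta|^{-\frac52})\quad(\zeta\to\pm\infty).
\]
These bounds may be differentiated. We put $J_1:=U_1(+\infty)-U_1(-\infty)$.
\end{lemma}

\begin{proof}
(1) The fluxes $f_1=\mu w'/\theta$ and $f_2=\kappa\theta'/\theta$ must solve
\[
f_1'=-\frac{\zeta\theta}{2\mu p_m}f_1,\qquad f_2'=-\frac{c_p\zeta\theta}{2\kappa p_m}f_2-\frac{\theta|f_1|^2}\mu .
\]
Given a continuous $\theta$ uniformly close to $\theta_*$, solve these equations, fixing $f_1(0)$ and $f_2(0)$ by $\int\theta f_1=\mu(w_+-w_-)$ and $\int\theta f_2=\kappa(\theta_r-\theta_l)$. The solutions, and their Lipschitz constants with respect to $\theta\in L^\infty$, are $O(\eps e^{-c_0\zeta^2})$. Hence $\theta\mapsto\theta_l+\kappa^{-1}\int_{-\infty}^\zeta\theta f_2$ is a contraction. Finally $U_0'=-\zeta\theta'/(2p_m)$, and integrating the equation for $f_2$ gives $J_0=(\mu c_p)^{-1}\int\theta|f_1|^2$.

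(2) The function $f=(\theta_1,w_1)$ must solve
\[\mathbf Df''+\tfrac\zeta2f'+\tfrac14f=\mathbf E_1f'+\mathbf E_0f,\]
where $\mathbf D$ is diagonal and positive, and $\mathbf D',\mathbf E_0,\mathbf E_1=O(\eps e^{-c_0\zeta^2})$. Consider a solution with $|f(0)|+|f'(0)|\le1$. Differentiating $\frac14|f|^2+\mathbf Df'\cdot f'$ shows that $f$ and $f'$ are bounded. Viewed as a first order equation for $f'$, the system has damping $\zeta/2$, so $f'=O(\langle\zeta\rangle^{-1})$. The differentiated system gives $f''=O(\langle\zeta\rangle^{-2})$ in the same way. Now
\[|(|\zeta|^{1/2}f)'|=2|\zeta|^{-1/2}\big|\tfrac\zeta2f'+\tfrac14f\big|\]
is integrable at infinity, so $|\zeta|^{1/2}f$ has limits $f_\pm$. Repeating the argument gives $f^{(j)}=O(\langle\zeta\rangle^{-1/2-j})$ and $f=f_\pm|\zeta|^{-1/2}+O(|\zeta|^{-5/2})$.

These bounds are uniform, so the linear map $(f(0),f'(0))\mapsto(f_-,f_+)$ depends continuously on the coefficients. It is injective when $\eps=0$. Indeed, a nonzero component with $f_\pm=0$ would have Gaussian decay and be an eigenfunction of $D\pd_\zeta^2+\frac\zeta2\pd_\zeta$ in $L^2(e^{\zeta^2/4D}d\zeta)$ with eigenvalue $-\frac14$. The spectrum of this operator is $\{-\frac12,-1,\dots\}$. Hence the map has a bounded inverse for small $\eps$. Finally $U_1'=-(\frac14\theta_1+\frac\zeta2\theta_1')/p_m$.
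\end{proof}

\subsection{Main result}
Given shock positions $X_\pm(t)$, the composite wave is
\[
Y^\sharp(t,x):=Y^C(x/\sqrt t)+(M_--Y_l)+(M_+-Y_r),
\]
where $M_+=S_{|\delta_+|}(x-X_+(t))$ if $\delta_+<0$, and $M_+$ is the centered rarefaction if $\delta_+\ge0$. We denote the shock speeds of the Riemann solution by $\sigma^0_\pm$. For a solution of \eqref{NSF}, the mass coordinate $x(t,q_1)$ is defined by
\begin{equation}\label{mass}
dx=\Big(\int_{\T^2}\rho\,dq'\Big)dq_1-\Big(\int_{\T^2}\rho u\,dq'\Big)dt,\qquad x(1,0)=0 .
\end{equation}
Let $Y^\flat(q_1)=\frac12(Y_++Y_-)+\frac12(Y_+-Y_-)\tanh q_1$.

\begin{theorem}\label{main}
For every state $Y_*$ there is $\eps_0>0$ with the following property. If
\[
\eps:=|Y_--Y_*|+|Y_+-Y_*|+\norm{Y(1,\cdot)-Y^\flat}_{H^4(\Omega)}\le\eps_0,
\]
then \eqref{NSF}--\eqref{data} has a unique global solution with $Y-Y^\flat\in C([1,\infty);H^4(\Omega))$. For each shock of the Riemann solution there is a curve $X_\pm(t)$, with $\dot X_\pm(t)\to\sigma_\pm^0$, such that
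\begin{equation}\label{conv}
\lim_{t\to\infty}\ \sup_{q\in\Omega}\big|Y(t,q)-Y^\sharp(t,x(t,q_1))\big|=0 .
\end{equation}
In addition, the following hold.

(1) The limits $\lim_{t\to\infty}\pm t^{-1/2}(X_\pm(t)-\sigma^0_\pm t)$ exist. They depend on the data only through $Y_\pm$, and are comparable to $|w_+-w_-|^2|\delta_\pm|^{-1/2}$.

(2) If $w_+=w_-$, then $\sup_t\norm{Y-Y^\sharp}_{L^2(\Omega)}=o(1)$. If $w_+\ne w_-$, then
\[\liminf_{t\to\infty}\ (\log t)^{-1}\norm{Y-Y^\sharp}^2_{L^2(\Omega)}>0 .\]
\end{theorem}

\begin{remark}
The threshold $\eps_0$ is the same for all wave patterns, including a pure vortex sheet. The case $w_+=w_-$ extends the stability of the patterns in \cite{HLM,KVW2,HL} to 3D perturbations. As far as we know, the case $w_+\neq w_-$ is new even for planar perturbations.
\end{remark}

\begin{remark}
The proof works for any transverse periods, with $\eps_0$ depending on them. It gives no result in the whole space $\R^3$, which is the setting of \cite{DHLX,HLWX,HX}.
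\end{remark}

\section{Proof of the main result}\label{s3}

\subsection{Some inequalities}
We use the sharp Poincar\'e inequality of Kang-Vasseur \cite{KV},
\begin{equation}\label{poin}
\int_0^1f^2dy-\Big(\int_0^1f\,dy\Big)^2\le\frac12\int_0^1y(1-y)|f'|^2dy .
\end{equation}
Fix a smooth nondecreasing function $H=H(\zeta)$, equal to $0$ for $\zeta\le-c_*/4$ and to $1$ for $\zeta\ge c_*/4$. Hardy's inequality and scaling give
\begin{equation}\label{hardy}
\int\Gamma f^2dx\lesssim\norm{f_x}^2+t^{-1/2}\Big(\int H_xf\,dx\Big)^2 .
\end{equation}
On a time interval, errors will be measured by
\[
[\![f]\!]:=\norm f_{L^2_tL^2_x}+\inf_{f=f_1+f_2}\big(\norm{f_1}_{L^1_tL^2_x}+\norm{f_2}_{L^{4/3}_tL^1_x}\big).
\]
If $\sup_t\norm\Phi\le1$, then $\norm\Phi_{L^\infty}^2\le2\norm{\Phi_x}$, and hence
\begin{equation}\label{pair}
\iint|f||\Phi|\,dxdt\lesssim[\![f]\!]\Big(1+\int\norm{\Phi_x}^2dt\Big).
\end{equation}

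\subsection{Transverse modes}
We separate the transverse mean from the other modes, a device also used in \cite{HXXY,Yuan}. Let $Y^a$ be the state whose densities of mass, momentum and total energy are the $\T^2$-averages of those of $Y$. We regard it as a function of $(t,x)$ through \eqref{mass}.

\begin{lemma}\label{trans}
If $\norm{Y-Y_*}_{L^\infty}+\norm{\nabla Y}_{H^3}\le\chi$ on $[1,T]$ and $\chi$ is small, then
\begin{equation}\label{high}
\norm{\nabla_{q'}Y}_{H^3}\lesssim\eps e^{-c_0t},\qquad\norm{\nabla Y(t)}_{H^3}^2\lesssim\eps^2+\int_1^te^{-c_0(t-\tau)}\norm{\nabla Y(\tau)}^2d\tau .
\end{equation}
Moreover $Y^a$ satisfies $v_t=u_x$ and $\PP(Y^a)=g$, with $\norm g+\norm{Y-Y^a}_{H^2(\Omega)}\lesssim\eps e^{-c_0t}$.
\end{lemma}

\begin{proof}
This is the energy method of Matsumura-Nishida \cite{MN}. Let $V=(V_\rho,V_\bu,V_\theta)=\pd_{q_j}(\rho,\bu,\theta)$ and $D_t=\pd_t+\bu\cdot\nabla$. Divide the last two equations of \eqref{NSF} by $\rho/\rho_*$ and differentiate the system:
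\begin{align*}
D_tV_\rho+\rho_*\dv V_\bu&=f_0,\\
\rho_*D_tV_\bu+\theta_*\nabla V_\rho+\rho_*\nabla V_\theta-\dv\mathbb S(V_\bu)&=f_1,\\
c_v\rho_*D_tV_\theta+p_*\dv V_\bu-\kappa\Delta V_\theta&=f_2 .
\end{align*}
The right sides are linear in $V$, and the product rules in $H^2$ and $H^3$ give
\[
\norm{f_0}_{H^3}+\norm{(f_1,f_2)}_{H^2}+\sum_{|n|\le3}\norm{[\pd^n,\bu\cdot\nabla]V}\lesssim\chi\big(\norm{V_\rho}_{H^3}+\norm{(V_\bu,V_\theta)}_{H^4}\big).
\]
For a small fixed $\vartheta>0$, put
\[
\mathcal E=\sum_{|n|\le3}\int\Big(\frac{\theta_*}{\rho_*}|\pd^nV_\rho|^2+\rho_*|\pd^nV_\bu|^2+\frac{c_v\rho_*}{\theta_*}|\pd^nV_\theta|^2\Big)+\vartheta\sum_{|n|\le2}\int\pd^nV_\bu\cdot\nabla\pd^nV_\rho\sim\norm V_{H^3}^2 .
\]
In the derivative of the first sum the first order terms cancel, and $\norm{\nabla(V_\bu,V_\theta)}^2_{H^3}$ is dissipated. For $|n|=3$, one derivative is moved off $f_1$ and $f_2$. The second sum dissipates $\vartheta\norm{\nabla V_\rho}_{H^2}^2$ at the cost of $C\vartheta\norm{\nabla(V_\bu,V_\theta)}_{H^3}^2$. Thus
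\[\dot{\mathcal E}+c_0\norm{\nabla V}_{H^2}^2\le C\chi\norm V^2 .\]
This gives the second bound in \eqref{high}. For $j=2,3$, $V$ has zero mean on $\T^2$, and Poincar\'e's inequality gives the first bound and the bound on $Y-Y^a$.

Finally, average the conservative form of \eqref{NSF} over $\T^2$. The mass equation for $Y^a$ is exact. The other averaged fluxes differ from those of $Y^a$ by $O(\norm{Y-Y^a}_{H^2})$ in $H^1$.
\end{proof}

\subsection{Construction of the radiation field}\label{rad}
The outgoing waves are $R_\pm(b_\pm)$, with constants $k_\pm$ in \eqref{bdef} to be determined.

\emph{Reflection at a shock.} Suppose $\delta<0$, so that $Y_r=\Sigma(|\delta|)$ and $\sigma^0=\sigma(|\delta|)$. By the second order contact, $\Sigma'(|\delta|)=R'(0)+O(\delta^2)$. Hence there are unique $\iota,n_1,n_2=O(\delta^2)$, with $n_2>0$, such that
\[
\Lambda(b):=\Sigma(|\delta|+(1+\iota)b)-R(b)\quad\text{satisfies}\quad\Lambda'(0)=n_1(1,-1/c_r,0,0)+n_2\be_s .
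\]
For the same reason, for small $b\ge0$,
\begin{equation}\label{Lam}
|\Lambda(b)|\lesssim(|\delta|+b)^2b,\qquad|\Lambda(b)-\Lambda'(0)b|\lesssim(|\delta|+b)b^2 .
\end{equation}
Define the reflected sound wave and the coefficient of the entropy wave by
\[
Z=n_1\sqrt{\frac{k(c_r+\sigma^0)}{(c_r-\sigma^0)(c_rt+x)}}\,(1,-1/c_r,0,0),\qquad\ell=n_2\sqrt{\frac{k\sigma^0}{c_r-\sigma^0}} .
\]
Their coefficients are $O(|\delta|^{3/2}\sqrt k)$, and
\begin{equation}\label{bstar}
\big(Z+\ell x^{-1/2}\be_s\big)\big|_{x=\sigma^0t}=\Lambda'(0)b_*(t),\qquad b_*(t):=\sqrt{\frac k{(c_r-\sigma^0)t}} .
\end{equation}
If $\delta\ge0$, we put $\iota=\ell=0$ and $Z=0$.

\emph{Matching at the contact.} At $x=0$ the outgoing waves have leading pressure $P_\pm t^{-1/2}$, where $P_\pm$ is a positive multiple of $\sqrt{k_\pm}$. The waves $Z_\pm$ have pressure $\varrho_\pm P_\pm t^{-1/2}$, where $\varrho_\pm=O(|\delta_\pm|^{3/2})$ does not depend on $k_\pm$. We require the pressure to be continuous and the velocity to jump by $J_0t^{-1/2}$:
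\begin{equation}\label{match}
(1+\varrho_+)P_+=(1+\varrho_-)P_-,\qquad\frac{(1-\varrho_+)P_+}{c_r}+\frac{(1-\varrho_-)P_-}{c_l}=J_0 .
\end{equation}
The solution satisfies $P_\pm\sim J_0\ge0$, and so it determines $k_\pm\sim J_0^2$. The sign in \eqref{J0} is essential here, since it makes the outgoing waves expansive.

Now $\ell_\pm$ are fixed, and Lemma \ref{contact} provides $Y^1$, $U_1$ and $J_1$, all of size $O(J_0)$. The velocity jump $J_1t^{-3/4}$ is carried by
\[N_+=\frac{J_1c_lc_r}{c_l+c_r}\,(t-x/c_r)^{-3/4}(1,1/c_r,0,0)\]
and its counterpart $N_-$. Let $\varpi=\varpi(x/t)$ be a smooth cutoff, equal to $1$ for $|x|\le c_*t/4$ and to $0$ for $|x|\ge c_*t/2$. We put
\begin{equation}\label{field}
\begin{aligned}
L_\pm&=Y^C+t^{-1/4}Y^1+\big[t^{-1/2}(U_0-U_0(\pm\infty))+t^{-3/4}(U_1-U_1(\pm\infty))\big]\be_u,\\
F_\pm&=R_\pm(b_\pm)-R_\pm(0)+Z_\pm+\varpi N_\pm,\\
\YY&=H(L_++F_+)+(1-H)(L_-+F_-).
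\end{aligned}
\end{equation}

\subsection{Construction of the profile, the weight function and the shifts}
Put $T_0=J_0^{-40}$, with $T_0=\infty$ if $J_0=0$. At each time the profile $\bar Y$ has a set $I\subset\{-,+\}$ of \emph{active} sides. An active side carries a viscous shock of strength $A_i(t)$ at a position $X_i(t)$. Let $\varphi\ge0$ be a mollifier in $x$ supported in $|x|\le c_*/4$.

\emph{For $1\le t<T_0$}, a side is active if $\delta<0$. In that case $A=|\delta|$, $X(1)=\sigma^0$ and $\bar M=S=S_A(x-X)$. Otherwise $\bar M=R(\varphi*\min\{b^0,\delta\})$. We set
\begin{equation}\label{early}
\bar Y=Y^C+\varpi(\YY-Y^C)+(\bar M_--Y_l)+(\bar M_+-Y_r).
\end{equation}

\emph{At $t=T_0$}, both sides become active. If $\delta<0$, we take for $X(T_0)$ the point of $[c_+T_0,c_rT_0]$ nearest to $X(T_0-)$. If $\delta\ge0$, we take $X(T_0)=c_+T_0$. From then on,
\begin{equation}\label{Adef}
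\hat b(t):=b(t,X(t)),\qquad A:=\hat b-\delta,\qquad\text{so that}\qquad X-c_+t=At-k/\hat b^2 .
\end{equation}
In particular $A(T_0)>0$. The side stays active until the first time $t_*\in[T_0,\infty]$ at which
\begin{equation}\label{stop}
tA^3\le k^2/100 .
\end{equation}
For $t\ge t_*$ it is inactive, and we replace $b$ by $\varphi*\min\{b,\delta\}$ in \eqref{field}.

\emph{For $t\ge T_0$}, on an active side, $S$, $\Sigma$, $\sigma$, $y$ and $d$ refer to the shock with parameter $A+\iota\hat b=A(1+O(A^2))$, centered at $X$. Let $h=h(A(x-X))$, where $h$ is smooth, $0\le h\le1$, $h=1$ on $(-\infty,-1]$ and $h=0$ on $[1,\infty)$. We set
\begin{equation}\label{late}
\bar Y=\YY+\sum_{i\in I}\big[S_i-\Sigma_i-(1-h_i)(\YY-\Sigma_i)\big].
\end{equation}

Let $\Phi=Y^a-\bar Y$. For any state function $f$, write $\bar f=f(\bar Y)$ and $\tilde f=f(Y^a)-\bar f$. With the coefficients in \eqref{consts}, define
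\begin{equation}\label{Wdef}
W_\pm=\frac1{\nu_*}\Big(\pm\nu_1c_*\tilde u+\frac{\nu_2}{\theta_p}\tilde\theta\Big),\qquad m_i=A_i|\pd_xy_i|\sim|\pd_xS_i|,\qquad m=\sum_{i\in I}m_i .
\end{equation}
The weight function and the shifts are
\begin{equation}\label{shift}
a=1+K\sum_{i\in I}A_iy_i,\qquad\dot X_\pm=\sigma_\pm+z_\pm,\qquad z_\pm=\pm\beta c_*^2\int W_\pm|\pd_xy_\pm|\,dx,
\end{equation}
where $K$ is a large constant. Between switching times, \eqref{shift} is an ODE for $(X_i)_{i\in I}$ with a locally Lipschitz right side.

\subsection{Proof of Theorem \ref{main}}
Local existence and uniqueness for $Y-Y^\flat\in H^4$ are classical \cite{Kaw}. The solution continues as long as $\norm{Y-Y_*}_{L^\infty}+\norm{\nabla Y}_{H^3}$ is small, because $\norm{Y_t}$ is then bounded. Fix a small $\chi>0$ and assume that on $[1,T]$
\begin{equation}\label{boot}
\norm{Y-Y_*}_{L^\infty}+\norm{\nabla Y}_{H^3}\le\chi,\qquad\norm\Phi\le1,\qquad E(t):=\int_1^t\sum_{i\in I}A_iz_i^2\,d\tau\le1 .
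\end{equation}
The times $T_0$ and $t_*^\pm$ divide $[1,T]$ into at most four intervals.

\begin{proposition}[Wave interaction estimates]\label{P1}
Assume \eqref{boot}. There is $\alpha=o(1)$ such that on each of these intervals, for some functions $\rr,j\ge0$ with $[\![\rr]\!]\le\alpha$,
\begin{gather}
\norm{\bar Y-Y_*}_{L^\infty}+\norm{\bar Y_x}+A_i+\int|\dot A_i|\,dt\le\alpha,\qquad\tfrac34c_*t\le|X_i|\le2c_*t,\label{H1}\\
\PP(\bar Y)=-\sum_{i\in I}z_i\pd_xS_i+r,\qquad|r|+|r_x|+|g|\le\rr,\label{H2}\\
|\bar Y_x|\le Cm+\alpha(t^{1/2}\Gamma+t^{-3/4}),\label{H3}\\
\Big|\pd_t(\bar p,\bar s)+\sum_{i\in I}\dot X_i\pd_x(p,s)(S_i)+(j,0)\Big|\le\alpha(m+\Gamma+t^{-5/4})+\rr .\label{H4}
\end{gather}
At each switching time, $\norm{\bar Y(t+)-\bar Y(t-)}_{H^1}^2\le\alpha+CE(t)$.
\end{proposition}

\begin{proposition}[A priori estimates]\label{P2}
There are $K$ and $\chi$ such that, for small $\alpha$, \eqref{boot}--\eqref{H4} on an interval $[t_0,t_1)$ imply
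\[
\sup_{[t_0,t_1)}\big(\norm\Phi^2+\norm{\tilde v_x}^2\big)+\int_{t_0}^{t_1}\Big(\norm{\Phi_x}^2+\sum_{i\in I}A_iz_i^2\Big)dt\lesssim\norm{\Phi(t_0)}^2+\norm{\tilde v_x(t_0)}^2+\alpha .
\]
\end{proposition}

\emph{Global existence.} By \eqref{Stail}, $\norm{\Phi(1)}_{H^1}^2\lesssim\eps$. Applying the two propositions on the successive intervals, we obtain
\begin{equation}\label{glob}
\sup_{[1,T]}\norm\Phi^2+\int_1^T\norm{\Phi_x}^2dt+E(T)=o(1).
\end{equation}
Since $\norm{\nabla Y}\lesssim\norm{\Phi_x}+\alpha+\eps$, \eqref{high} gives $\norm{\nabla Y}_{H^3}=o(1)$. Then $\norm{\Phi_x}$, $\norm\Phi_{L^\infty}$ and $\norm{Y-Y_*}_{L^\infty}$ are $o(1)$ as well. For small $\eps$ this strictly improves \eqref{boot}, also across the switching times. So the solution is global, and \eqref{glob} holds with $T=\infty$.

\emph{Convergence.} After the last switching time, $\norm{\Phi}_{L^\infty}$ is Lipschitz in $t$, and $\norm\Phi_{L^\infty}^4\lesssim\norm{\Phi_x}^2$ is integrable. Hence $\norm\Phi_{L^\infty}\to0$ and $z_i\to0$.

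We now use Lemma \ref{motion} below. If $\delta<0$, the side remains active and $A\to|\delta|$, so $\dot X\to\sigma^0$. If $\delta\ge0$, then either the side is eventually inactive or $A\to0$. In both cases \eqref{bdist} shows that $\norm{\bar Y-Y^\sharp}_{L^\infty}\to0$. With Lemma \ref{trans}, this proves \eqref{conv}.

\emph{Proof of (1).} If $\delta<0$, then $z\in L^2(1,\infty)$, so $t^{-1/2}\int_1^tz\to0$. This settles the case $J_0=0$. If $J_0>0$, Lemma \ref{motion} gives $\sigma-\sigma^0=(1+\iota)\sigma'(|\delta|)b_*+O(\delta^{-2}t^{-1})$ for large $t$. The limit in (1) is therefore
\[2(1+\iota)\sigma'(|\delta|)\sqrt{k/(c_r-\sigma^0)}\sim J_0|\delta|^{-1/2}.\]

\emph{Proof of (2).} By \eqref{glob} and Lemma \ref{trans}, it suffices to estimate $\norm{\bar Y-Y^\sharp}$. If $J_0=0$, this difference consists of the Gaussian term $t^{-1/2}(U_0-U_0(\infty))\be_u$ and mollification errors, and its norm is $o(1)$. Let $J_0>0$, and let $t$ be large.

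If $\delta_+<0$, the entropy component of $\bar Y-Y^\sharp$ is at least $\frac12\ell_+x^{-1/2}$ on $\sqrt t\log t\le x\le c_*t/2$, and $\ell_+>0$.

If $\delta_+\ge0$, then by \eqref{Adef} and \eqref{stop}, a right shock, if present, satisfies $X\ge c_rt-C_kt^{2/3}$. Enlarging $C_k$, we find from \eqref{bdef} that $|\bar Y-Y^\sharp|\gtrsim\sqrt{k/(c_rt-x)}$ on $2C_kt^{2/3}\le c_rt-x\le c_*t/4$. In both cases integration gives (2). \hfill$\blacksquare$

\section{Proof of Proposition \ref{P1}}\label{s4}
By \eqref{boot} and \eqref{shift}, $|z_i|\lesssim\chi$. This gives the bound on $X_i$ in \eqref{H1}. The smallness of $A_i$ used here is maintained by continuity, thanks to part (1) of the next lemma.

\subsection{Estimates on the shock strengths}

\begin{lemma}\label{motion}
Let $T_0\le t<t_*$ and $B=\min\{A,\hat b\}$.

(1) We have $tB^3\le10$, $\ t^{-3/8}\le A\le|\delta|+B$, $\ |\dot A|\lesssim(A+|z|)/t$ and $\int|\dot A|\,dt=o(1)$.

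(2) If the time $t_*$ is reached, then $\delta>A(t_*)$ and $\delta\ge t_*^{-3/8}$.

(3) We have $|\YY(t,X)-\Sigma|\lesssim1/t$. If $\delta<0$, then also $|\delta|^{3/2}t^{-1/2}\hat b\lesssim1/t$, and $|\hat b-b_*|\lesssim\delta^{-2}t^{-1}$ for $t\ge C|\delta|^{-3}$.
\end{lemma}

\begin{proof}
(1) Since $c_r+\hat b=c_++A$,
\begin{equation}\label{Adot}
\dot A=\dot B=b_x(t,X)\big(z-\tfrac12A+O(A^2)\big).
\end{equation}
The choice of $X(T_0)$ and \eqref{bdef} give $T_0B^3\le k$. When $tB^3\ge1$, we have $tb_x\ge(1+2k)^{-1}$, and so
\[
\frac d{dt}(tB^3)\le B^3-\tfrac54AB^2+3B^2|z|\le-\tfrac14AB^2+3B^2|z|\le9Az^2 .
\]
As $E\le1$, it follows that $tB^3\le10$. Next, $tA^3>k^2/100$ and $k\sim T_0^{-1/20}$ imply $A\gtrsim t^{-11/30}$, and hence $A\ge t^{-3/8}$.

By \eqref{Adot}, the positive part of $\dot A$ is at most $|z|/t$. Its integral is at most $(\int_{T_0}^\infty t^{-2+3/8}dt)^{1/2}=o(1)$. The integral of the negative part exceeds this by at most $A(T_0)=o(1)$.

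(2) At $t=t_*$, the value $A=A(t_*)$ is the minimum of the strength on $[T_0,t_*]$. Since $\sigma\ge c_+$ and $X(T_0)\ge c_+T_0$,
\[At-k/\hat b^2=X-c_+t\ge-\int_{T_0}^t|z|\,d\tau\ge-(t/A)^{1/2}.\]
Thus $kA^2/\hat b^2\le tA^3+(tA^3)^{1/2}\le k/5$. So $\hat b>2A$, that is, $\delta>A$. If $t_*>T_0$, (1) now gives $\delta\ge t_*^{-3/8}$. If $t_*=T_0$, the same bound follows from $2\delta>\hat b\ge(k/T_0)^{1/3}$.

(3) For $x\ge c_*t/2$, Lemma \ref{contact} gives
\begin{equation}\label{outer}
\YY=R(b)+Z+\ell x^{-1/2}\be_s+O(t^{-3/2}).
\end{equation}
If $\delta\ge0$, then $R$ passes through $Y_+$, and $|R(\hat b)-\Sigma|\lesssim A^3\lesssim1/t$.

Let $\delta<0$. Then $\Sigma-R(\hat b)=\Lambda(\hat b)$ and $\hat b\lesssim t^{-1/3}$. If $t\le C_1|\delta|^{-3}$, the claims follow from \eqref{Lam} and $|\delta|^{3/2}t^{-1/2}\lesssim1/t$.

Now let $t\ge C_1|\delta|^{-3}$ with $C_1$ large. The projection at $T_0$ does not increase $|X-\sigma^0t|$, so
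\begin{equation}\label{drift}
|X-\sigma^0t|\le C\int_{T_0}^t\hat b\,d\tau+(t/|\delta|)^{1/2}.
\end{equation}
The right side is at most $Ct^{2/3}\le|\delta|t/6$, while $c_r-\sigma^0\ge|\delta|/3$. Therefore $k/\hat b^2=c_rt-X+\hat bt\ge|\delta|t/6$, and $\hat b\lesssim(|\delta|t)^{-1/2}$. Inserting this in \eqref{drift}, with $\hat b\lesssim\tau^{-1/3}$ for earlier times, gives $|X-\sigma^0t|\lesssim(t/|\delta|)^{1/2}$. Hence
\[k/\hat b^2=(c_r-\sigma^0)t+O\big((t/|\delta|)^{1/2}\big),\qquad\text{and so}\qquad|\hat b-b_*|\lesssim\delta^{-2}t^{-1}.\]
By \eqref{Lam}, \eqref{bstar} and \eqref{outer},
\[
|\YY(t,X)-\Sigma|\lesssim(|\delta|+\hat b)\hat b^2+\delta^2|\hat b-b_*|+|\delta|^{3/2}t^{-3/2}|X-\sigma^0t|+t^{-3/2}\lesssim1/t .\qedhere
\]
\end{proof}

\subsection{Estimates on the radiation field}
Put $[Y]=|(p_x,u_x)|+|Y_{xx}|+|Y_x|^2$. For a constant state $Y_c$, the form of $\PP$ gives
\begin{equation}\label{bil}
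|\PP(Y_1+Y_2-Y_c)-\PP(Y_1)-\PP(Y_2)|\lesssim|Y_1-Y_c|[Y_2]+|Y_2-Y_c|[Y_1]+|Y_{1,x}||Y_{2,x}| .
\end{equation}
Below we estimate the residuals themselves. Their $x$-derivatives obey the same bounds. Indeed, by Lemmas \ref{shock} and \ref{contact} and by \eqref{bder}, a further derivative does not worsen any majorant that we use. Note here that $b_x/b\lesssim1$ for $t\ge T_0$.

\emph{The region $|x|\le c_*t/2$.} In $\PP(L_\pm)$, the terms of orders $t^{-1}$ and $t^{-5/4}$ vanish by Lemma \ref{contact}. What remains are terms quadratic in the corrections, and the terms $u_t-(\nu u_x/v)_x$ of the momentum equation. Thus
\begin{equation}\label{PL}
|\PP(L_\pm)|\lesssim\eps t^{-3/2}\langle\zeta\rangle^{-3/2}\qquad\text{for }\pm\zeta\ge-c_*/4 .
\end{equation}
We also have $|L_+-Y_r|\lesssim\eps(e^{-c_0\zeta^2}+t^{-1/4}\langle\zeta\rangle^{-1/2})$ and $[L_+]\lesssim\eps t^{-1}\langle\zeta\rangle^{-5/2}$ there.

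The field $F_+$ is $O(J_0t^{-1/2})$, with first derivatives $O(J_0t^{-3/2})$. It solves the inviscid system linearized at $Y_r$, up to $O(J_0t^{-7/4})$. On an inactive side with $t\ge t_*$, Lemma \ref{motion}(2) shows that $\min\{b,\delta\}=b$ in this region, and the mollification changes $b$ only by $O(J_0t^{-3/2})$.

On the support of $H_x$, \eqref{match} and the choice of $N_\pm$ show that $L_++F_+$ and $L_-+F_-$ differ by $O(\eps/t)$, with derivatives $O(\eps t^{-3/2})$. So the gluing in \eqref{field} contributes $O(\eps t^{-3/2})$ on a set of length $O(\sqrt t)$. Altogether, \eqref{bil} yields
\begin{equation}\label{inner}
\norm{\PP(\YY)}_{L^2(|x|\le c_*t/2)}\lesssim\eps t^{-5/4}.
\end{equation}

\emph{The region $x\ge c_*t/2$, for $t\ge T_0$.} On an active side we restrict further to $x\le X+1/A$. Apply \eqref{bil} with $Y_1=R(b)$ and $Y_2=L_++Z$. By \eqref{PL} and \eqref{bil}, $\norm{\PP(Y_2)}\lesssim\eps t^{-5/4}$. By \eqref{bder}, $|\PP(Y_1)|\lesssim b_{xx}+b_x^2$, which is $O(1/t)$ in $L^1\cap L^\infty$.

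The last bound survives mollification. Indeed, $\pd_x^2\min\{b,\delta\}$ is a measure of mass at most $2/t$, and the commutator with the convective term is at most $Ct^{-1}\varphi*\pd_x\min\{b,\delta\}$. This argument also applies to $b^0$, where it gives $O(\min\{\eps,1/t\})$.

If $\delta\ge0$, the interaction terms in \eqref{bil} are $O(t^{-3/2})$ in $L^1\cap L^\infty$. If $\delta<0$, they are $O(|\delta|^{3/2}t^{-1/2}\hat b+t^{-3/2})$, which is $O(1/t)$ by Lemma \ref{motion}(3). Since $T_0\to\infty$ as $\eps\to0$, these terms and \eqref{inner} are all $o(1)$ in $[\![\cdot]\!]$.

\subsection{Estimates for $t<T_0$}
The cutoff $\varpi$ in \eqref{early} adds to \eqref{inner} an error of $L^2$ norm $O(J_0/t+\eps e^{-c_0t})$. Its time integral is $O(J_0\log T_0+\eps)=o(1)$; the first term is absent if $J_0=0$. The rarefactions were estimated above, and $\PP(S_i)=-z_i\pd_xS_i$.

It remains to apply \eqref{bil} to $\bar M_+$ and the rest of \eqref{early}, and likewise on the left. The rest equals $Y_r$ for $x\ge c_*t/2$, up to $O(\eps e^{-c_0\zeta^2})$. It differs from $Y_r$ by $O(\eps)$, and its $x$-derivatives are $O(\eps)$ in $L^2$. For a shock, \eqref{Stail} and $X\ge3c_*t/4$ bound the $L^2$ norm of the interaction by $C\eps Ae^{-c_0At}$. For a rarefaction the bound is $C\eps e^{-c_0t}$. Both have time integral $O(\eps)$, and \eqref{H2} follows.

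\subsection{Estimates near a shock for $t\ge T_0$}
Let $\xi=x-X$. We claim that the part of $r$ which is not bounded by $C|\PP(\YY)|$ satisfies
\begin{equation}\label{rshock}
|r|\lesssim t^{-1}(A+|z|)\,e^{-c_0A|\xi|}.
\end{equation}
By Lemma \ref{motion}, $tA^2\ge t^{1/4}$. For $c_*t/2\le x\le X+1/A$,
\begin{equation}\label{near}
|\YY_t|+|\YY_x|+|\YY_{xx}|\lesssim1/t,\qquad|\YY-\Sigma|\lesssim(1+|\xi|)/t .
\end{equation}

For $\xi\ge1/A$ we have $\bar Y=S$ and $r=\dot A\,\pd_AS$, so \eqref{rshock} follows from \eqref{Stail}.

For $\xi\le-1/A$, the shock adds $S-\Sigma$ to the profile. By \eqref{bil}, the additional error is at most a constant times
\[|\dot A||\pd_A(S-\Sigma)|+|\YY-\Sigma||S'|+|S-\Sigma|\big(|\YY_x|+|\YY_{xx}|\big).\]
Where $x\ge c_*t/2$, we use \eqref{Stail} and \eqref{near}. Where $x\le c_*t/2$, the factor $1/t$ in \eqref{rshock} comes from $A|\xi|\gtrsim t^{5/8}$. This also covers the overlap with the left wave.

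For $|\xi|\le1/A$, write $\bar Y=S+n$ with $n=h(\YY-\Sigma)$. By \eqref{near} and \eqref{bder},
\[|n|\lesssim1/(tA),\qquad|n_x|\lesssim1/t,\qquad|n_{xx}|\lesssim A/t .\]
Consequently
\[r=(\pd_t+\dot X\pd_x)n+(\mathbf A(\bar Y)-\dot X)n_x+O\big((A+|z|)/t\big).\]
We have
\[(\pd_t+\dot X\pd_x)\YY=(\dot X-c_r-b)b_xR'(b)+O(t^{-3/2})=O\big((A+|z|)/t\big),\]
and the derivatives of $h$ and $\Sigma$ along the shock contribute $O(|\dot A|)$. Further, Lemma \ref{motion}(3) and \eqref{outer} give $\YY-\Sigma=(b-\hat b)R'(\hat b)+O(1/t)$. Hence
\[n_x=O(1/t)\,R'(\hat b)+O(A/t).\]
Since $R'(\hat b)$ is an eigenvector of $\mathbf A(R(\hat b))$ with eigenvalue $c_++A$, we have $(\mathbf A(\bar Y)-\dot X)R'(\hat b)=O(A+|z|)$. This proves \eqref{rshock}.

The right side of \eqref{rshock} has $L^1\cap L^2$ norm at most a constant times
\[t^{-1}+t^{-1}|z|/A\le t^{-1}+t^{-7/16}\sqrt A\,|z| .\]
By H\"older's inequality and $E\le1$, this is $o(1)$ in $L^{4/3}\cap L^2$ on $t\ge T_0$. Together with Lemma \ref{trans}, this completes the proof of \eqref{H2}.

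\subsection{Estimates on the derivatives and the jumps}
In $\YY_x$, the term $Y^C_x$ is $O(\eps t^{1/2}\Gamma)$. All other terms are $O(\eps t^{-3/4})$, except $b_x$, which is bounded by $1/t$ and by $o(1)$. The cutoffs contribute terms of the same size. This proves \eqref{H3}, and the remaining bounds in \eqref{H1} are clear from the construction and Lemma \ref{motion}.

For \eqref{H4}, we let $-j$ be the contribution of $b_t$ and $b^0_t$ to $\bar p_t$. It is nonpositive, because the pressure increases along $R$ and the mollifier and cutoffs are nonnegative. The other terms of $\pd_t(p,s)(\YY)$, and those containing $\varpi_t$, are $O(\eps\Gamma+\eps t^{-5/4})$. Near a shock with $t\ge T_0$,
\[\bar Y_t+\dot XS'=h\YY_t-\dot XAh'\,(\YY-\Sigma)+O(|\dot A|e^{-c_0A|\xi|}).\]
The second term on the right is $O(m/(tA^2))=o(1)m$, and the third is bounded as in \eqref{rshock}. This proves \eqref{H4}.

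Finally we estimate the jumps. Since $\norm{\bar Y_x}=o(1)$, only the $L^2$ norm matters. Up to $o(1)$ in $L^2$, we may drop the mollifier and replace each shock layer by a sharp jump at $X$, the latter at the cost $O(\sqrt A)$.

At $T_0$, extending the radiation beyond the support of $\varpi$ changes the profile by $O(k\log(T_0/k))+o(1)=o(1)$ in squared norm, by \eqref{bdist}. If $\delta\ge0$, the new shock sits at the outer edge of the fan. If $\delta<0$, moving the shock costs $C\delta^2|X(T_0)-X(T_0-)|$. The point $\sigma^0T_0$ lies in $[c_+T_0,c_rT_0]$, at distance at least $|\delta|T_0/3$ from the ends. So this cost is at most
\[C\delta^2\Big(\sqrt{E(T_0)T_0/|\delta|}-|\delta|T_0/3\Big)_+\le CE(T_0).\]
At $t_*$ we have $A<\delta$, and by \eqref{bder} the squared cost is at most
\[C\int_\delta^{\delta+A}(b-\delta)^2\Big(t_*+\frac{2k}{b^3}\Big)db+o(1)\lesssim t_*A^3+k+o(1)=o(1).\]
This proves Proposition \ref{P1}. \hfill$\blacksquare$

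\section{Proof of Proposition \ref{P2}}\label{s5}
We may assume $\alpha\le\chi$, so that $\norm\Phi_{L^\infty}+|z_i|\lesssim\chi$. Unbarred quantities now refer to $Y^a$. Put
\[
D=\frac1{v_*}\int\Big(\nu\tilde u_x^2+\mu|\tilde w_x|^2+\frac\kappa{\theta_*}\tilde\theta_x^2\Big)dx,\qquad G^S=\int m|\Phi|^2dx,\qquad G^C=\int\Gamma|\Phi|^2dx .
\]
By \eqref{shift} and \eqref{H3},
\begin{equation}\label{basic}
\sum_{i\in I}A_iz_i^2\lesssim G^S,\qquad\int|\bar Y_x|^2|\Phi|^2dx\lesssim\alpha^2(G^S+G^C+t^{-3/2}).
\end{equation}

\subsection{Estimates on $\norm\Phi$}
We use the relative entropy multiplied by $\bar\theta$,
\[\eta=c_v\tilde\theta+\bar p\,\tilde v-\bar\theta\tilde s+\tfrac12(\tilde u^2+|\tilde w|^2).\]
By Taylor expansion,
\begin{equation}\label{eta}
\eta=\frac12\Big(\frac{\tilde p^2}{c_*^2}+\tilde u^2+|\tilde w|^2+\frac{\theta_*}{c_p}\tilde s^2\Big)+O(\chi|\Phi|^2).
\end{equation}

\begin{lemma}\label{L1}
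If $K$ is large and then $\chi$ is small,
\[
\frac d{dt}\int a\eta\,dx+c_0(D+G^S)\lesssim\alpha G^C+\alpha t^{-5/4}+\sum_{i\in I}|\dot A_i|+\int\rr|\Phi|\,dx .
\]
\end{lemma}

\begin{proof}
Let $p(\cdot|\cdot)$ and $\theta(\cdot|\cdot)$ be the remainders of the first order Taylor expansions of $p$ and $\theta$, as functions of $(v,s)$, at $(\bar v,\bar s)$. Let $\Xi=(-\tilde p,\tilde u,\tilde w,\tilde\theta)$. From $d(c_v\theta)=\theta\,ds-p\,dv$ and \eqref{lag} we obtain
\begin{equation}\label{ident}
\eta_t+(\tilde p\tilde u)_x=\bar s_t\,\theta(\cdot|\cdot)-\bar v_t\,p(\cdot|\cdot)+\mathcal V-\Xi\cdot\big(\mathbf J(\bar Y)\PP(\bar Y)-\mathbf J(Y^a)g\big),
\end{equation}
where
\[
\mathcal V=\frac{\tilde\theta}\theta(Q-\bar Q)-\frac{\tilde\theta^2}{\theta\bar\theta}\bar Q+\nu\tilde u\Big(\frac{u_x}v-\frac{\bar u_x}{\bar v}\Big)_x+\mu\tilde w\cdot\Big(\frac{w_x}v-\frac{\bar w_x}{\bar v}\Big)_x .
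\]
We multiply by $a$ and integrate. Fix $\vartheta>0$ so small that
\begin{equation}\label{gap}
(1+\vartheta)^2\max\{\nu_1,\nu_2\}/\nu_*<1-2\vartheta .
\end{equation}
Let $\norm f_i^2=\int f^2|\pd_xy_i|\,dx$, $\bar W_i=\int W_i|\pd_xy_i|\,dx$ and $\Phi_\pm^\perp=(\tilde p\mp c_*\tilde u,\tilde w,\tilde s)$. By \eqref{Wdef},
\begin{equation}\label{dec}
\Phi=W_ir_i+O(|\Phi_i^\perp|+\chi|\Phi|).
\end{equation}

$\bullet$ {\bf Viscous terms.} Integrate all second derivatives by parts, including the one in $\bar Q$. No derivative of $v$ appears. With $\Psi=(\tilde u,\tilde w,\tilde\theta)$, and $K\chi\le1$,
\[
\int a\mathcal V\le-(1-C\chi)D+C\int\Big[(|\bar Y_x|+|a_x|)|\Phi||\Psi_x|+(|\bar Y_x|+|a_x|)^2|\Phi|^2\Big].
\]
Since $|a_x|\le Km$ and $m\lesssim\alpha^2$, \eqref{basic} gives
\[\int a\mathcal V\le-(1-\vartheta)D+CK^2\alpha^2(G^S+G^C+t^{-3/2}).\]

$\bullet$ {\bf Derivatives of the weight.} By \eqref{eta}, $c_*\eta\mp\tilde p\tilde u\ge c_0|\Phi^\perp_\pm|^2-C\chi|\Phi|^2$. Also $\pm\pd_xy_\pm>0$ and $\dot X_\pm=\pm c_*+O(\chi)$. Hence
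\[
\int(a_t\eta+a_x\tilde p\tilde u)\le-c_0K\sum_iA_i\norm{\Phi_i^\perp}_i^2+CK\chi G^S+CK\sum_i|\dot A_i| .
\]

$\bullet$ {\bf Hyperbolic terms.} We have $\bar v_t=-\bar p_t/\bar c^2+\bar v\bar s_t/c_p$. The function $p=v^{-\gamma}e^{(\gamma-1)s}$ is convex, so the term $j$ in \eqref{H4} makes a nonpositive contribution. By \eqref{yode}, the $i$-th shock contributes $c_*^{-1}d_i|\pd_xy_i|+O(\chi m_i)$ to $-\bar v_t$, and $O(\chi m_i)$ to $\bar s_t$. By \eqref{dec},
\[p(\cdot|\cdot)=\beta c_*W_i^2+O(|\Phi||\Phi_i^\perp|+\chi|\Phi|^2).\]
Therefore the first two terms on the right of \eqref{ident} contribute at most
\[
\sum_i\big(\beta d_i\norm{W_i}_i^2+CA_i\norm\Phi_i\norm{\Phi_i^\perp}_i\big)+CK\chi G^S+C\alpha(G^C+t^{-5/4})+C\int\rr|\Phi| .
\]

$\bullet$ {\bf Shifts.} We have $\Xi\cdot\mathbf J(Y_*)r_\pm=\tilde p/c_*^2\pm\tilde u/c_*=2W_\pm/c_*^2+O(|\Phi^\perp_\pm|+\chi|\Phi|)$. By \eqref{H2}, \eqref{yode} and \eqref{shift}, the last term of \eqref{ident} contributes at most
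\[
\sum_i\big(-2\beta d_i\bar W_i^2+CA_i\norm\Phi_i\norm{\Phi_i^\perp}_i\big)+CK\chi G^S+C\int\rr|\Phi| .
\]

$\bullet$ {\bf Conclusion.} Recall that $d_i\sim A_i$ and $\norm\Phi_i\sim\norm{W_i}_i+\norm{\Phi_i^\perp}_i$. For $K$ large and $K\chi$ small, the sum of all terms localized at the shocks is at most
\[(1+\vartheta)\sum_i\beta d_i\big(\norm{W_i}_i^2-\bar W_i^2\big)-c_0G^S .\]
Using $y_i$ as the variable, \eqref{poin} and \eqref{yode} give
\[\beta d_i\big(\norm{W_i}_i^2-\bar W_i^2\big)\le\tfrac12(1+\vartheta)\nu_*\norm{\pd_xW_i}^2 .\]
The two shocks may use the dissipation on the same set, because the cross terms cancel:
\[
\frac{\nu_*}2\big(\norm{\pd_xW_+}^2+\norm{\pd_xW_-}^2\big)=\frac1{\nu_*v_*}\int\Big(\nu_1\,\nu\tilde u_x^2+\nu_2\frac\kappa{\theta_*}\tilde\theta_x^2\Big)\le\frac{\max\{\nu_1,\nu_2\}}{\nu_*}D .
\]
The lemma now follows from \eqref{gap}.
\end{proof}

From now on $K$ is fixed.

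\subsection{Estimates on $\norm{\tilde v_x}$}

\begin{lemma}\label{L2}
With $\phi=\log(v/\bar v)$,
\[
\frac d{dt}\int\Big(\frac\nu2\phi_x^2-\tilde u\phi_x\Big)dx+c_0\norm{\Phi_x}^2\lesssim D+G^S+\alpha(G^C+t^{-3/2})+\norm\rr^2 .
\]
\end{lemma}

\begin{proof}
Let $f=\mathbf J(\bar Y)\PP(\bar Y)-\mathbf J(Y^a)g$. Since $v_t=u_x$, the component $f_1=\bar v_t-\bar u_x$ does not involve $g$. Thus $\norm f^2+\norm{\pd_xf_1}^2\lesssim G^S+\norm\rr^2$ by \eqref{H2}. From \eqref{lag},
\[
\phi_t=\frac{u_x}v-\frac{\bar u_x}{\bar v}-\frac{f_1}{\bar v},\qquad\nu\phi_{xt}-\tilde u_t=\tilde p_x+f_2-\nu\Big(\frac{f_1}{\bar v}\Big)_x .
\]
The time derivative in the statement equals $\int\phi_x(\nu\phi_{xt}-\tilde u_t)+\int\tilde u_x\phi_t$. Moreover
\[\tilde p_x=-p\phi_x+\tilde\theta_x/v+O(|\bar Y_x||\Phi|),\qquad|\Phi_x|\lesssim|\phi_x|+|\Psi_x|+|\bar Y_x||\Phi| .\]
We conclude by Young's inequality and \eqref{basic}.
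\end{proof}

\subsection{Estimates near the contact wave}
The next lemma is a variant of the weighted estimate of Huang-Li-Matsumura \cite{HLM}.

\begin{lemma}\label{L3}
$\displaystyle\int_{t_0}^tG^Cd\tau\lesssim1+\int_{t_0}^t\big(\norm{\Phi_x}^2+G^S\big)d\tau$.
\end{lemma}

\begin{proof}
Write $\mathbf BY_{xx}$ as $(\mathbf BY_x)_x$ plus a quadratic form in $Y_x$, and subtract the equations for $Y^a$ and $\bar Y$:
\begin{equation}\label{pert}
\Phi_t+(\bar c^2\tilde u_x,\tilde p_x,0,0)=\mathsf F_x+\mathsf E+\big((\bar c^2-c^2)u_x,0,0,0\big),
\end{equation}
where
\[
|\mathsf F|\lesssim\mathsf G:=|\Phi_x|+|\bar Y_x||\Phi|,\qquad|\mathsf E|\lesssim|\Phi_x|^2+|\bar Y_x|\mathsf G+\sum_i|z_i|m_i+\rr .
\]
We call a function of time \emph{harmless} if its integral is bounded by the right side of the lemma plus $C\alpha\int G^C$. By \eqref{basic} and \eqref{pair}, $\norm{\mathsf G}^2$ and $\int|\mathsf E||\Phi|$ are harmless.

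\emph{Acoustic components.} Integration by parts in \eqref{pert} gives
\[\frac d{dt}\int t^{-1/2}H\tilde p\tilde u\,dx=\frac12\int t^{-1/2}H_x(\tilde p^2+\bar c^2\tilde u^2)\,dx+\mathsf R,\]
with
\[
|\mathsf R|\lesssim t^{-3/2}+\norm{\mathsf G}^2+\int|\mathsf E||\Phi|+t^{-1/2}\int\big(|\bar Y_x|+|\Phi_x|\big)|\Phi|^2 .
\]
By \eqref{H3}, $t^{-1/2}|\bar Y_x|\lesssim m+\alpha\Gamma+t^{-5/4}$. Also
\[t^{-1/2}\int|\Phi_x||\Phi|^2\lesssim t^{-1/2}\norm{\Phi_x}^{3/2}\lesssim t^{-2}+\norm{\Phi_x}^2 .\]
So $\mathsf R$ is harmless. By Jensen's inequality, $t^{-1/2}|\int H_x(\tilde p,\tilde u)|^2$ is then harmless too.

\emph{Shear and entropy components.} Let $f=(\tilde w,\tilde s)$ and $\hat f(t)=\int H_xf\,dx$. Since $\norm{H_t}+\norm{H_{xx}}\lesssim t^{-3/4}$, \eqref{pert} gives $|\hat f'|\lesssim t^{-3/4}\norm{\mathsf G}+\int H_x|\mathsf E|$. Therefore
\[
\tfrac12t^{-1/2}|\hat f|^2\le\frac d{dt}\big(t^{1/2}|\hat f|^2\big)+Ct^{-1/4}|\hat f|\norm{\mathsf G}+C|\hat f|\int_{|\zeta|\le c_*/4}|\mathsf E|\,dx .
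\]
On the last set, \eqref{H1} gives $m_i\lesssim A_i^2e^{-c_0A_it}\lesssim\alpha/t$, and so $|\bar Y_x|\lesssim\alpha t^{-1/2}$. The integral of $m_i$ over this set is at most $C\min\{A_i,t^{-1/2}\}\le C\sqrt{A_i}\,t^{-1/4}$. Hence the last term is bounded by a constant times
\[
\norm{\Phi_x}^2+t^{-1/4}|\hat f|\big(\norm{\mathsf G}+\sqrt{G^S}\big)+|\hat f|\int_{|\zeta|\le c_*/4}\rr\,dx .
\]
We have $|\hat f|\lesssim\min\{\norm\Phi_{L^\infty},t^{-1/4}\}$. So the term with $\rr$ is estimated as in \eqref{pair}, and $t^{1/2}|\hat f|^2\lesssim1$. By Young's inequality, $t^{-1/2}|\hat f|^2$ is harmless.

Now \eqref{hardy} shows that $G^C$ is harmless. For small $\alpha$ this is the assertion.
\end{proof}

\subsection{Proof of Proposition \ref{P2}}
Add a small fixed multiple of the inequality of Lemma \ref{L2} to that of Lemma \ref{L1}. The resulting energy is equivalent to $\norm\Phi^2+\norm{\tilde v_x}^2$. Integrating in time, and using \eqref{H1}, \eqref{pair} and Lemma \ref{L3}, we obtain
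\begin{multline*}
\norm{\Phi(t)}^2+\norm{\tilde v_x(t)}^2+\int_{t_0}^t\big(\norm{\Phi_x}^2+G^S\big)d\tau\\
\lesssim\norm{\Phi(t_0)}^2+\norm{\tilde v_x(t_0)}^2+\alpha+\alpha\int_{t_0}^t\big(\norm{\Phi_x}^2+G^S\big)d\tau .
\end{multline*}
The last term is absorbed when $\alpha$ is small, and \eqref{basic} gives the bound on the shifts. This proves Proposition \ref{P2}, and with it Theorem \ref{main}. \hfill$\blacksquare$

\end{document}
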